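\documentclass[12pt,a4paper,reqno]{article}

\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\defini}{\textbf}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title{Continuity of the Ising transition for graphs with fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spontaneous magnetisation of the Ising model is conjectured to vanish at the critical point on every transitive graph that has a phase transition. We prove this, with power-law bounds, for all unimodular transitive graphs whose growth is superpolynomial, or polynomial of degree at least~$9$. In particular, the transition is continuous on every group of intermediate growth. The proof combines an inequality of Lebowitz with a H\"older estimate on the energy, which holds uniformly over all finite graphs of bounded degree.
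\end{abstract}

\section{Introduction}

Two basic predictions are made about percolation and the Ising model on transitive graphs. The first is that the phase transition is continuous. The second is that its location is determined by the local structure of the graph. For Bernoulli bond percolation, both are now theorems. Schramm's Locality Conjecture was proved for graphs of polynomial growth by Contreras, Martineau and Tassion \cite{CMT} and in general by Easo and Hutchcroft \cite{EH}. The absence of an infinite critical cluster, conjectured in \cite{BS}, was recently obtained on $\mathbb Z^d$ through the programme of Kozma and Nitzan \cite{KN,BR}, and on all quasi-transitive graphs with $p_c<1$ in \cite{OAI}. This paper is about continuity for the Ising model.

We first state the problem precisely. Graphs are simple and locally finite, and transitive graphs are assumed to be infinite and connected. Let $\cG=(V,E)$ be a graph and let $\beta,h\ge0$. For a finite set $S\subset V$, write $\la\cdot\ra_{S,\beta,h}$ for the expectation under the probability measure on $\{-1,1\}^S$ with weights proportional to
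\[
\exp\Big(\beta\sum_{xy\in E,\ x,y\in S}\sigma_x\sigma_y+h\sum_{x\in S}\sigma_x\Big).
\]
Put $\sigma_A=\prod_{x\in A}\sigma_x$. By Griffiths' inequalities, $\la\sigma_A\ra_{S,\beta,h}$ is non-decreasing in $S$, $\beta$ and $h$. We denote by $\la\cdot\ra_{\beta,h}$ the limit as $S\uparrow V$. When $\cG$ is transitive, we fix a vertex $o$ and set
\[
m_\cG(\beta,h)=\la\sigma_o\ra_{\beta,h},\qquad
m^*_\cG(\beta)=\lim_{h\downarrow0}m_\cG(\beta,h),\qquad
\beta_c(\cG)=\inf\{\beta:m^*_\cG(\beta)>0\}.
\]
The \defini{spontaneous magnetisation} $m^*_\cG(\beta)$ is also the expectation of $\sigma_o$ in the plus state. The continuity conjecture says that $m^*_\cG(\beta_c)=0$ for every transitive graph with $\beta_c<\infty$.

On the hypercubic lattice, the conjecture was proved by Yang \cite{Yang} in dimension $2$, by Aizenman and Fern\'andez \cite{AF} in dimensions at least $4$, and by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} in dimension $3$. These proofs use an exact solution or reflection positivity, and the lace expansion \cite{Sakai} requires a small parameter. Beyond lattices, Raoufi \cite{RaoufiExp} treated amenable graphs of exponential growth, without any rate. Hutchcroft \cite{HutIsing} treated non-amenable unimodular graphs, with power-law bounds. To our knowledge, no case of intermediate growth was known.

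\paragraph{Continuity for graphs of fast growth}

A transitive graph is \defini{unimodular} if it satisfies the mass-transport principle: $\sum_x f(o,x)=\sum_x f(x,o)$ for every $f:V^2\to[0,\infty]$ that is invariant under the diagonal action of the automorphism group. All Cayley graphs and all amenable transitive graphs are unimodular, see \cite[Chapter 8]{LyP}.

\begin{theorem}\label{thm:main}
Let $\cG$ be a unimodular transitive graph whose growth is superpolynomial, or polynomial of degree at least $9$. Then $m^*_\cG$ is continuous on $[0,\infty)$. In particular, $m^*_\cG(\beta_c)=0$ and there is a unique Gibbs measure at $\beta_c$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} does not settle the whole conjecture. It says nothing about non-unimodular graphs, or about polynomial growth of degree at most $8$. Among finitely generated groups, the only ones left out are the virtually nilpotent groups whose growth degree is at most $8$.
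\end{remark}

We prove a quantitative statement which is uniform in the graph. Write $B_r$ for the ball of radius $r$ centred at $o$. Given $d\ge1$, $c>0$ and $D>8$, let $\mathbb G(d,c,D)$ be the collection of unimodular transitive graphs of degree at most $d$ such that $|B_r|\ge cr^D$ for every integer $r\ge1$.

\begin{theorem}\label{thm:quant}
Let $d\ge 1$, $c>0$ and $D>8$, and set $a=\frac{D-8}{32(D+1)}$. There is a constant $C=C(d,c,D)$ such that the following holds for all $\cG,\cH\in\mathbb G(d,c,D)$, all $\beta,\beta'\ge0$ and all $h>0$.
\begin{enumerate}
\item[(i)] $0\le m_\cG(\beta,h)-m^*_\cG(\beta)\le Ch^a$.
\item[(ii)] $|m^*_\cG(\beta)-m^*_\cG(\beta')|\le C|\beta-\beta'|^{a/(1+a)}$.
\item[(iii)] If the rooted balls of radius $R\ge1$ in $\cG$ and $\cH$ are isomorphic, then
\[|m^*_\cG(\beta)-m^*_\cH(\beta)|\le CR^{-a/3}.\]
\end{enumerate}
\end{theorem}

On a unimodular graph of superpolynomial growth, we thus have $m_\cG(\beta_c,h)=O(h^a)$ for every $a<1/32$. Item (iii) says that the spontaneous magnetisation is local in the sense of Schramm, uniformly in the temperature and including at the critical point.

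To prove (i), we compare the fields $h$ and $h/2$. We first show that halving the field changes the correlation between two neighbouring spins by $O(h^{1/8})$. An inequality of Lebowitz \cite{Leb} then transfers this estimate to two spins at distance $r$, at a cost which is only \emph{linear} in $r$. Finally, by the GHS inequality \cite{GHS}, the magnetisation can be read from the two-point function in any ball of volume much larger than $1/h$. When $D>8$, such a ball can be chosen with radius much smaller than $h^{-1/8}$, so that the two magnetisations must be close.

\paragraph{Uniform control of the energy}

The first of these steps is the main one, and it needs no assumption on the growth. Call a graph \defini{admissible} if it is finite and non-empty, or unimodular transitive. For such a graph, define the \defini{energy per site} by
\[
u_\cG(\beta,h)=\frac12\,\EE\sum_{z\sim o}\la\sigma_o\sigma_z\ra_{\beta,h},
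\]
where the root $o$ is chosen uniformly at random if $\cG$ is finite.

\begin{proposition}\label{prop}
Let $\cG$ be an admissible graph with degrees at most $d$. For all $\beta>0$ and $0<h'\le h$, we have
\[
u_\cG(\beta,h)-u_\cG(\beta,h')\le\frac{14\,d}{\sqrt{\tanh\beta}}\;h^{1/8}.
\]
\end{proposition}

Let $u^*_\cG(\beta)=\lim_{h\downarrow0}u_\cG(\beta,h)$. This is the zero-field energy if $\cG$ is finite, and the energy of the plus state otherwise. Proposition~\ref{prop} rules out a latent heat in the following strong sense.

\begin{theorem}\label{thm:energy}
For all $d\ge1$ and $\beta_0>0$, there is a constant $C$ such that every admissible graph $\cG$ with degrees at most $d$ satisfies
\[
\forall\beta,\beta'\ge\beta_0,\qquad|u^*_\cG(\beta)-u^*_\cG(\beta')|\le C|\beta-\beta'|^{1/9}.
\]
\end{theorem}

For amenable transitive graphs, continuity of the energy without a modulus is due to Raoufi \cite{RaoufiGibbs}. In Theorem~\ref{thm:energy}, a finite graph is not required to have any symmetry.

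Several ideas of the proof come from earlier work. Lemma~\ref{lem:arms} is a version of the two-arm estimate of Aizenman, Kesten and Newman \cite{AKN}, in the ``two-ghost'' form given by Hutchcroft \cite{HutLoc}. Applying such estimates to the Ising model, by regarding part of a graphical representation as a random environment, is an idea of \cite{HutIsing}. Summing Lebowitz's inequality along a path goes back to the work of Lebowitz and Pfister on surface tension \cite{LPf}. What we add is an energy estimate that involves no geometric constant other than the degree, and the observation that it competes with the volume growth.

\subsection*{Organisation of the paper}

Proposition~\ref{prop} is proved in Section~\ref{sec:energy}, by means of random currents. The three theorems are derived from it in Section~\ref{sec:proofs}. Section~\ref{sec:leb} contains a proof of Lebowitz's inequality and the consequence of it that we need. The Griffiths and FKG inequalities, and the basic facts on Gibbs measures, can be found in \cite[Chapter 3]{FV}.

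\section{Uniform control of the energy}\label{sec:energy}

We first bound the response of an edge to the field by the fourth root of a two-arm probability for a pair of sourceless currents. We then show that this probability is $O(\sqrt h)$. The parameter $\beta>0$ is fixed throughout the section and often omitted.

\subsection{Random currents}

Let $S\subset V$ be finite and let $h>0$. Add to the graph induced by $S$ a \defini{ghost} vertex $g$, joined to every vertex of $S$. Put $J_e=\beta$ on the edges of $\cG$ and $J_e=h$ on the ghost edges. A \defini{current} $n$ assigns a non-negative integer $n_e$ to each edge, and its weight is $w(n)=\prod_eJ_e^{n_e}/n_e!$. Its set of \defini{sources} $\partial n$ consists of the vertices $v\in S$ for which $\sum_{e\ni v}n_e$ is odd. No parity is recorded at $g$. Writing $Z_S=\sum_{\partial n=\emptyset}w(n)$, we have
\[
\la\sigma_A\ra_S=\frac1{Z_S}\sum_{\partial n=A}w(n).
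\]
For an event $\mathsf E$ concerning a pair of currents, set
\[
Z_S^{A}[\mathsf E]=\sum_{\partial n_1=A,\ \partial n_2=\emptyset}w(n_1)w(n_2)\one_{\mathsf E}(n_1,n_2),
\qquad \PP_S(\mathsf E)=\frac{Z_S^\emptyset[\mathsf E]}{Z_S^2}.
\]
An edge of $\cG$ is \defini{open} if $n_1+n_2$ is positive on it. The \defini{cluster} $K_v$ is the connected component of $v$ for the open edges of $\cG$; ghost edges are not used to form clusters. The \defini{charge} of a set $K$ is $N(K)=\sum_{v\in K}(n_1+n_2)_{vg}$. A cluster of charge zero contains an even number of sources of $n_1$.

We use the switching lemma \cite{GHS,Aiz} in the form of \cite[Lemma 2.2]{ADS}. Let $n_1$ range over the currents on a finite multigraph, and $n_2$ over the currents on a subgraph containing two vertices $x$ and $y$. In this statement only, sources are recorded at every vertex. Denoting symmetric difference by $\oplus$, the lemma says that
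\[
\sum_{\substack{\partial n_1=A\\ \partial n_2=\{x\}\oplus\{y\}}}w(n_1)w(n_2)
=\sum_{\substack{\partial n_1=A\oplus\{x\}\oplus\{y\}\\ \partial n_2=\emptyset}}w(n_1)w(n_2)\,\one_{x\leftrightarrow y},
\]
where $x\leftrightarrow y$ means that $x$ and $y$ are joined by a path of the subgraph on which $n_1+n_2$ is positive. Write $\la\cdot\,;\cdot\ra$ for covariances. Taking $x=g$, we obtain
\begin{align}
\la\sigma_y\ra_S^2&=\PP_S\big(N(K_y)\ge1\big),\label{eq:square}\\
Z_S^2\,\la\sigma_A;\sigma_y\ra_S&=Z_S^{A\oplus\{y\}}\big[N(K_y)=0\big].\label{eq:cov}
\end{align}

\subsection{The response of an edge is controlled by a two-arm event}

For $x\in S$, let $\chi_S(x)=\sum_{y\in S}\la\sigma_x;\sigma_y\ra_S$. We begin with an analogue of \eqref{eq:square} for this quantity.

\begin{lemma}\label{lem:two}
For every $x\in S$, we have $\big(h\chi_S(x)\big)^2\le2\,\PP_S\big(N(K_x)=2\big)$.
\end{lemma}

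\begin{proof}
Let $U$ be the union of the clusters of charge zero. Fixing $U$ forces both currents to vanish on the ghost edges at $U$ and on the edges leaving $U$, and it imposes nothing on the edges inside $U$. Let $G_U(x,y)=\la\sigma_x\sigma_y\ra_{U,\beta,0}$ if $x,y\in U$, and $G_U(x,y)=0$ otherwise. Summing over the values of $U$ in \eqref{eq:cov} gives $\la\sigma_x;\sigma_y\ra_S=\EE_S[G_U(x,y)]$. By Jensen's inequality,
\[
\chi_S(x)^2\le\sum_{y,y'\in S}\EE_S\big[G_U(x,y)G_U(x,y')\big].
\]
We apply the switching lemma in zero field inside $U$, and sum over $U$ again, to get
\[
\EE_S\big[G_U(x,y)G_U(x,y')\big]=Z_S^{-2}\,Z_S^{\{y\}\oplus\{y'\}}\big[y\in K_x,\ N(K_x)=0\big].
\]
In a pair of currents counted on the right-hand side, $y'$ also belongs to $K_x$, by parity. Add one unit to $n_1$ on the edge $yg$ and one unit on the edge $y'g$. This produces a sourceless pair with $N(K_x)=2$. If $y\neq y'$, the weight is multiplied by $h^2$ and the new pair arises from two ordered pairs $(y,y')$. If $y=y'$, the weight is multiplied by $h^2/2$ and the new pair arises only once. The lemma follows.
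\end{proof}

For an edge $e$ of $\cG$, let $\mathsf A_e$ be the event that its endpoints lie in distinct clusters, one of charge exactly $2$ and the other of positive charge.

\begin{lemma}\label{lem:response}
For every edge $e=xz$ with $x,z\in S$, we have
\[
h\,\frac{\partial}{\partial h}\la\sigma_x\sigma_z\ra_S\le2\sqrt2\;\PP_S(\mathsf A_e)^{1/4}.
\]
\end{lemma}

\begin{proof}
For a connected set $C\subset S$, consider the pairs of currents that live on the edges inside $C$ and on the ghost edges at $C$, and for which $C$ is a single cluster. Among these pairs, let
\begin{itemize}
\item $W_v(C)$ be the total weight of those with $\partial n_1=\{v\}$ and $\partial n_2=\emptyset$,
\item $W_+(C)$ be the total weight of the sourceless ones with $N(C)\ge1$,
\item $W_{=2}(C)$ be the total weight of the sourceless ones with $N(C)=2$.
\end{itemize}
Let $v\in T\subset S$. Decomposing according to the cluster of $v$ in $T$, and using \eqref{eq:square} and Lemma~\ref{lem:two}, we get
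\begin{align}
\sum_{v\in C\subset T}W_v(C)\,Z_{T\setminus C}^2&=Z_T^2\,\la\sigma_v\ra_T,\label{eq:W1}\\
\sum_{v\in C\subset T}W_+(C)\,Z_{T\setminus C}^2&=Z_T^2\,\la\sigma_v\ra_T^2,\label{eq:Wplus}\\
\sum_{v\in C\subset T}W_{=2}(C)\,Z_{T\setminus C}^2&=Z_T^2\,\PP_T\big(N(K_v)=2\big)\ge\tfrac12Z_T^2\big(h\chi_T(v)\big)^2.\label{eq:W2}
\end{align}

By \eqref{eq:cov}, the derivative that we want to bound is
\[
\sum_{y\in S}\la\sigma_x\sigma_z;\sigma_y\ra_S=Z_S^{-2}\sum_{y\in S}Z_S^{\{x,z\}\oplus\{y\}}\big[N(K_y)=0\big].
\]
In each term, $K_y$ contains an even number of sources, so it contains exactly one of $x$ and $z$. Let $I$ be the contribution of the case $x\in K_y$. The other case is symmetric, so it suffices to prove that $(hI)^4\le4\,\PP_S(\mathsf A_e)$.

Fix the value $C$ of $K_z$. It contains neither $x$ nor $y$, and its only source is $z$. Summing over the currents on $S\setminus C$ with the help of \eqref{eq:cov}, we find
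\[
I=\sum_{C\ni z,\ C\not\ni x}\frac{W_z(C)\,Z_{S\setminus C}^2}{Z_S^2}\;\chi_{S\setminus C}(x).
\]
By \eqref{eq:W1}, the fractions in this sum add up to at most $1$. The Cauchy--Schwarz inequality and \eqref{eq:W2} therefore give
\[
(hI)^2\le2\sum_{\substack{C\ni z,\ C'\ni x\\ C\cap C'=\emptyset}}\frac{W_z(C)\,W_{=2}(C')\,Z_{S\setminus(C\cup C')}^2}{Z_S^2}
=2\sum_{C'\ni x,\ C'\not\ni z}\frac{W_{=2}(C')\,Z_{S\setminus C'}^2}{Z_S^2}\;\la\sigma_z\ra_{S\setminus C'},
\]
where the equality is \eqref{eq:W1} with $T=S\setminus C'$. The fractions in the last sum again add up to at most $1$. A second application of the Cauchy--Schwarz inequality, followed by \eqref{eq:Wplus}, yields
\[
(hI)^4\le4\sum_{\substack{C\ni z,\ C'\ni x\\ C\cap C'=\emptyset}}\frac{W_+(C)\,W_{=2}(C')\,Z_{S\setminus(C\cup C')}^2}{Z_S^2}.
\]
The last sum equals $\PP_S\big(K_x\ne K_z,\ N(K_x)=2,\ N(K_z)\ge1\big)$, which is at most $\PP_S(\mathsf A_e)$.
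\end{proof}

\subsection{Two-arm events are rare}

The next lemma concerns Bernoulli percolation in a random environment. Let $\cG$ be an admissible graph. Let $F\subset E$ and $M\subset V$ be random subsets, whose joint law is automorphism-invariant if $\cG$ is infinite. Conditionally on $(F,M)$, the edges of $F$ are open independently with probability $p\in(0,1)$, and all the other edges are open. Write $\omega_e$ for the indicator that $e$ is open. A cluster is \defini{marked} if it meets $M$. Let $\mathsf T_e$ be the event that the endpoints of $e$ lie in distinct clusters, one of which is finite and marked while the other is infinite or marked.

When $\cG$ is finite, the uniform root is independent of everything else and is included in $\PP$ and $\EE$. The mass-transport principle then amounts to exchanging two sums.

\begin{lemma}\label{lem:arms}
If the degrees of $\cG$ are at most $d$, then
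\[
\EE\sum_{e\ni o}\one_{\mathsf T_e}\le\frac{\sqrt{2d\,\PP(o\in M)}}{p}.
\]
\end{lemma}

\begin{proof}
Fix $t>0$. For a finite cluster $K$, let $Y(K)$ be the sum of $p-\omega_e-t$ over the edges $e\in F$ that have at least one endpoint in $K$.

Condition on $(F,M)$ and on the root. Explore $K_o$ by revealing, one at a time, the edges of $F$ that touch the part of the cluster found so far. Let $Y_j$ be the sum of $p-\omega_e-t$ over the first $j$ revealed edges. Hoeffding's lemma gives $\EE[e^{8t(p-\omega_e)}]\le e^{8t^2}$, so that $(e^{8tY_j})$ is a supermartingale. Hence $\sup_jY_j$ exceeds $s\geq 0$ with probability at most $e^{-8ts}$. If $K_o$ is finite, the final value of $Y_j$ is $Y(K_o)$. Therefore,
\begin{equation}\label{eq:mart}
\EE\big[\one_{o\in M}\one_{|K_o|<\infty}\,Y(K_o)_+\big]\le\frac{\PP(o\in M)}{8t}.
\end{equation}

Let $k_e\in\{0,1,2\}$ be the number of finite marked clusters that contain an endpoint of $e$. Denote by $k_e^0$ and $k_e^1$ its values when $e$ is declared closed and open respectively. The difference $k_e^0-k_e^1$ is equal to $1$ if $\mathsf T_e$ occurs once $e$ is closed, and to $0$ otherwise. Averaging over $\omega_e$ first, we get
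\begin{equation}\label{eq:edge}
\EE\big[\one_{e\in F}\,k_e\,(p-\omega_e)\big]=p(1-p)\,\EE\big[\one_{e\in F}(k_e^0-k_e^1)\big]=p\,\PP(\mathsf T_e).
\end{equation}

For $x,z\in V$, define
\[
\varphi(x,z)=\frac{p-\omega_{xz}-t}{|\{x,z\}\cap K_x|}\quad\text{if $xz\in F$ and $K_x$ is finite and marked,}
\]
and $\varphi(x,z)=0$ otherwise. For an edge $e=xz$, we have $\varphi(x,z)+\varphi(z,x)=\one_{e\in F}\,k_e\,(p-\omega_e-t)$. For a finite marked cluster $K$, we have $\sum_{x\in K}\sum_z\varphi(x,z)=Y(K)$. We now use the mass-transport principle three times: once along the edges, and twice to average over a finite cluster. This gives
\begin{align*}
\frac12\,\EE\sum_{e\ni o}\one_{e\in F}\,k_e\,(p-\omega_e-t)
&=\EE\sum_z\varphi(o,z)
=\EE\Big[\one_{K_o\text{ finite and marked}}\,\frac{Y(K_o)}{|K_o|}\Big]\\
&\le\EE\Big[\one_{|K_o|<\infty}\,\frac{|K_o\cap M|}{|K_o|}\,Y(K_o)_+\Big]\\
&=\EE\big[\one_{o\in M}\one_{|K_o|<\infty}\,Y(K_o)_+\big].
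\end{align*}
The signed transports cause no difficulty, because $\sum_z|\varphi(x,z)|\le d(1+t)$. Combining this with \eqref{eq:mart}, \eqref{eq:edge} and $k_e\le2$, we obtain
\[
p\,\EE\sum_{e\ni o}\one_{\mathsf T_e}\le2td+\frac{\PP(o\in M)}{4t}.
\]
It remains to optimise over $t$.
\end{proof}

\subsection{The energy is H\"older continuous in the field}

We can now prove Proposition~\ref{prop}. Let $s>0$ denote the value of the field.

The law $\PP_{S,s}$ is a product measure conditioned on an event that involves only parities. Given the parities of the two currents, their values on the various edges are thus independent. Let $F$ be the set of edges of $\cG$ on which both currents are even, and let $M$ be the set of vertices of positive charge. The open edges then form a percolation as in Lemma~\ref{lem:arms}, with
\[
p=1-\frac1{\cosh^2\beta}=\tanh^2\beta.
\]
Each current has mean $s\la\sigma_v\ra_S\le s$ on the edge $vg$, so that $\PP_{S,s}(v\in M)\le2s$.

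If $\cG$ is finite, we take $S=V$ and write $\PP_s=\PP_{V,s}$. If $\cG$ is infinite, $\PP_{S,s}$ converges as $S\uparrow V$ to an invariant measure $\PP_s$ with the same conditional structure. Indeed, the probability that a sourceless current is even on a finite set $L$ of edges is
\[
\Big\la\prod_{e\in L}\cosh(J_e)\,e^{-J_e\sigma_e}\Big\ra_S,\qquad\text{where }\sigma_{xy}=\sigma_x\sigma_y\text{ and }\sigma_{vg}=\sigma_v.
\]
These quantities determine the law of the parities, and they converge to invariant limits. In both cases, Lemma~\ref{lem:arms} gives
\begin{equation}\label{eq:arms}
\EE\sum_{e\ni o}\PP_s(\mathsf T_e)\le\frac{2\sqrt{ds}}{\tanh^2\beta}.
\end{equation}

We claim that
\begin{equation}\label{eq:limsup}
\limsup_{S\uparrow V}\PP_{S,s}(\mathsf A_e)\le\PP_s(\mathsf T_e).
\end{equation}
If $\cG$ is finite, this follows from $\mathsf A_e\subset\mathsf T_e$. Otherwise, fix $k\ge1$. Let $\mathsf T_e^k$ be the event that the endpoints of $e$ lie in distinct clusters, one of which is marked and has at most $k$ vertices, while the other is marked or has more than $k$ vertices. This event depends on finitely many edges, and $\limsup_k\mathsf T^k_e\subset\mathsf T_e$. On $\mathsf A_e\setminus\mathsf T_e^k$, the cluster of some endpoint of $e$ has more than $k$ vertices and charge $2$. Given the currents on the edges of $\cG$, the vertices of $S$ belong to $M$ independently, each with probability at least $\tanh^2s$. Hence $\PP_{S,s}(\mathsf A_e\setminus\mathsf T_e^k)$ tends to $0$ as $k\to\infty$, uniformly in $S$. Letting $S\uparrow V$ and then $k\to\infty$ proves \eqref{eq:limsup}.

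Integrate Lemma~\ref{lem:response} between $h'$ and $h$, and let $S\uparrow V$. By \eqref{eq:limsup} and the reverse Fatou lemma, every edge $e=xz$ satisfies
\[
\la\sigma_x\sigma_z\ra_{\beta,h}-\la\sigma_x\sigma_z\ra_{\beta,h'}\le2\sqrt2\int_{h'}^h\PP_s(\mathsf T_e)^{1/4}\,\frac{\mathrm ds}s.
\]
We sum over the edges at the root and use H\"older's inequality together with \eqref{eq:arms}:
\[
u_\cG(\beta,h)-u_\cG(\beta,h')\le\sqrt2\,d^{3/4}\int_0^h\Big(\frac{2\sqrt{ds}}{\tanh^2\beta}\Big)^{1/4}\frac{\mathrm ds}s
=\frac{8\cdot2^{3/4}\,d^{7/8}}{\sqrt{\tanh\beta}}\;h^{1/8}.
\]
Since $8\cdot2^{3/4}<14$, Proposition~\ref{prop} is proved.\hfill\qed

\begin{remark}
The exponent $1/8$ results from three square roots: two in Lemma~\ref{lem:response} and one in Lemma~\ref{lem:arms}. It is the only reason for the condition $D>8$. Unimodularity is used only in Lemma~\ref{lem:arms}.
\end{remark}

\section{Proof of the theorems}\label{sec:proofs}

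We first recall how the model behaves in a positive field. The GHS inequality \cite{GHS} states that $h\mapsto\la\sigma_x\ra_{S,\beta,h}$ is concave on $[0,\infty)$. This function vanishes at $0$ and is bounded by $1$, so
\begin{equation}\label{eq:ghs}
\sum_{y\in S}\la\sigma_x;\sigma_y\ra_{S,\beta,h}\le\frac1h.
\end{equation}
Every term of this sum is non-negative, by Griffiths' inequality.

\begin{lemma}\label{lem:beta}
Let $\cG$ have degrees at most $d$ and let $h>0$. For every vertex $v$ and every edge $xz$, the functions $\beta\mapsto\la\sigma_v\ra_{\beta,h}$ and $\beta\mapsto\la\sigma_x\sigma_z\ra_{\beta,h}$ are Lipschitz with constant $2d/h$.
\end{lemma}

\begin{proof}
It suffices to work in a finite set $S$. The functions $\sigma_x+\sigma_z\pm\sigma_x\sigma_z$ are increasing in the spins. The FKG inequality therefore gives
\[
\la\sigma_v;\sigma_{x'}\sigma_{z'}\ra\le\la\sigma_v;\sigma_{x'}+\sigma_{z'}\ra
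\qquad\text{and}\qquad
\la\sigma_x\sigma_z;\sigma_{x'}\sigma_{z'}\ra\le\la\sigma_x+\sigma_z;\sigma_{x'}+\sigma_{z'}\ra.
\]
Summing the left-hand sides over the edges $x'z'$ gives the two derivatives in $\beta$, which are non-negative. By \eqref{eq:ghs}, they are at most $d/h$ and $2d/h$ respectively.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\cG$ and $\cH$ be transitive graphs whose rooted balls of radius $R$ are isomorphic. Then $|m_\cG(\beta,h)-m_\cH(\beta,h)|\le(\cosh h)^{-2R}$ for all $\beta\ge0$ and $h>0$.
\end{lemma}

\begin{proof}
Let $\la\cdot\ra$ be the model on $B_R$. Let $\la\cdot\ra'$ be the model obtained from it by joining each vertex at distance $R$ from $o$ to the ghost through an extra edge, with coupling $\lambda$. By Griffiths' inequalities, both magnetisations lie between $\la\sigma_o\ra$ and $\sup_\lambda\la\sigma_o\ra'$.

Let $n_1$ be a current for $\la\cdot\ra'$ with source $o$, and let $n_2$ be an independent sourceless current for $\la\cdot\ra$, each sampled proportionally to its weight. By the switching lemma, $\la\sigma_o\ra'-\la\sigma_o\ra$ is $\la\sigma_o\ra'$ times the probability that $n_1+n_2$ vanishes on all the ordinary ghost edges at $K_o$. On this event, $n_1$ must use an extra edge at a vertex of $K_o$, so that $|K_o|>R$. Given the currents on all the other edges, the two currents vanish on a given ordinary ghost edge with probability at most $(\cosh h)^{-2}$, independently for distinct edges. The event thus has probability at most $(\cosh h)^{-2R}$.
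\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
In this proof, $C_1,C_2,\dots$ depend only on $d$, $c$ and $D$. Set $\beta_0=\frac1{2d}$. Since $d\tanh\beta_0<1$, the usual high-temperature bound gives $m^*_\cG(\beta_0)=0$. By monotonicity in $\beta$, it is therefore enough to prove (i) for $\beta\ge\beta_0$. We may also assume that $h\le1$. Write $m=m_\cG(\beta,h)$ and $m'=m_\cG(\beta,h/2)$, so that $0<m'\le m\le1$.

\textbf{We first bound the two-point function from below.} Every edge contributes a non-negative amount to $u_\cG(\beta,h)-u_\cG(\beta,h/2)$. By Proposition~\ref{prop} and transitivity, we thus have
\[
\la\sigma_x\sigma_z\ra_{\beta,h}-\la\sigma_x\sigma_z\ra_{\beta,h/2}\le C_1h^{1/8}\qquad\text{for every edge }xz.
\]
Proposition~\ref{prop:leb} below then gives, for every integer $r\ge1$ and every $y\in B_r$,
\begin{equation}\label{eq:lower}
\la\sigma_o\sigma_y\ra_{\beta,h/2}\ge m^2-\frac{C_1\,r\,h^{1/8}}{m^2}.
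\end{equation}

\textbf{We now bound its average from above.} Keep only the terms $y\in B_r$ in \eqref{eq:ghs}, applied with field $h/2$, and let $S\uparrow V$. We obtain
\begin{equation}\label{eq:upper}
\frac1{|B_r|}\sum_{y\in B_r}\la\sigma_o\sigma_y\ra_{\beta,h/2}\le m'^2+\frac2{h|B_r|}.
\end{equation}

Comparing \eqref{eq:lower} with \eqref{eq:upper} and multiplying by $m^2$, we find
\[
(m-m')^4\le m^2(m^2-m'^2)\le C_1\,r\,h^{1/8}+\frac{2}{c\,h\,r^D}.
\]
Choose $r=\lceil h^{-9/(8(D+1))}\rceil$. Each of the two terms on the right is then at most a constant times $h^{(D-8)/(8(D+1))}=h^{4a}$. We have shown that
\[
m_\cG(\beta,h)-m_\cG(\beta,h/2)\le C_2h^a.
\]
Summing this inequality over the fields $h,h/2,h/4,\dots$ proves (i), with some constant $C_3$.

By (i) and Lemma~\ref{lem:beta}, every $h>0$ satisfies
\[
|m^*_\cG(\beta)-m^*_\cG(\beta')|\le2C_3h^a+\frac{2d\,|\beta-\beta'|}h.
\]
Taking $h=|\beta-\beta'|^{1/(1+a)}$ proves (ii). Similarly, (i) and Lemma~\ref{lem:local} give
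\[
|m^*_\cG(\beta)-m^*_\cH(\beta)|\le2C_3h^a+(\cosh h)^{-2R}.
\]
Since $\cosh h\ge e^{h^2/4}$ for $h\le1$, the choice $h=R^{-1/3}$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorems of Gromov, Trofimov, Bass and Guivarc'h and their finitary version \cite{TT}, a transitive graph satisfies one of the following: either $|B_r|$ is comparable to $r^k$ for some integer $k$, or $|B_r|/r^k\to\infty$ for every $k$. A graph as in the statement therefore belongs to $\mathbb G(d,c,9)$ for some $d$ and $c$, and $m^*_\cG$ is continuous by Theorem~\ref{thm:quant}(ii). Since $\beta_c\ge\frac1{2d}>0$ and $m^*_\cG$ vanishes on $[0,\beta_c)$, it also vanishes at $\beta_c$. The plus and minus states then coincide at $\beta_c$, which gives uniqueness of the Gibbs measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $h'\downarrow0$ in Proposition~\ref{prop} and use Lemma~\ref{lem:beta}. For all $\beta,\beta'\ge\beta_0$ and $h>0$, we get
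\[
|u^*_\cG(\beta)-u^*_\cG(\beta')|\le\frac{28\,d}{\sqrt{\tanh\beta_0}}\,h^{1/8}+\frac{d^2\,|\beta-\beta'|}h.
\]
The choice $h=|\beta-\beta'|^{8/9}$ completes the proof.
\end{proof}

\section{Lebowitz's inequality revisited}\label{sec:leb}

Lebowitz \cite{Leb} used the first inequality below to show that two ordered states with the same energy have the same even correlations. For us, its useful feature is that it makes a \emph{ratio} of two-point functions Lipschitz on the graph. Errors therefore add up along a path, instead of being multiplied by a constant at every step. The proof of \eqref{eq:leb} is the classical duplication argument of Ginibre \cite{Gin}.

\begin{proposition}\label{prop:leb}
Let $\cG$ be a transitive graph, $\beta\ge0$ and $h\ge h'>0$. Write $\la\cdot\ra=\la\cdot\ra_{\beta,h}$ and $\la\cdot\ra'=\la\cdot\ra_{\beta,h'}$. For all finite sets $A,B\subset V$, we have
\begin{equation}\label{eq:leb}
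\big|\la\sigma_A\ra\la\sigma_B\ra'-\la\sigma_A\ra'\la\sigma_B\ra\big|\le\la\sigma_A\sigma_B\ra-\la\sigma_A\sigma_B\ra'.
\end{equation}
Let $m=\la\sigma_o\ra$, and assume that $\la\sigma_x\sigma_z\ra-\la\sigma_x\sigma_z\ra'\le\varepsilon$ for every edge $xz$. Then, for every $y\in B_r$,
\[
\la\sigma_o\sigma_y\ra'\ge m^2-\frac{r\varepsilon}{m^2}.
\]
\end{proposition}

\begin{proof}
It suffices to prove \eqref{eq:leb} in a finite set $S$. Let $\sigma$ and $\sigma'$ be independent configurations with fields $h$ and $h'$, and put $\tau_x=\sigma_x\sigma'_x$. Given $\tau$, the configuration $\sigma$ is an Ising model with couplings $\beta(1+\tau_x\tau_y)$ and fields $h+h'\tau_x$, all of which are non-negative. By Griffiths' first inequality, the variable
\[
(\sigma_A-\sigma'_A)(\sigma_B+\sigma'_B)=(1-\tau_A)(1+\tau_B)\,\sigma_A\sigma_B
\]
has non-negative conditional expectation. Expanding the product, we get
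\[
\la\sigma_A\ra'\la\sigma_B\ra-\la\sigma_A\ra\la\sigma_B\ra'\le\la\sigma_A\sigma_B\ra-\la\sigma_A\sigma_B\ra'.
\]
Exchanging $A$ and $B$ gives \eqref{eq:leb}.

For $x\in V$, set $\rho(x)=\la\sigma_o\sigma_x\ra'/\la\sigma_o\sigma_x\ra$. By Griffiths' second inequality, the denominator is at least $m^2$, which is positive. Given an edge $xz$, apply \eqref{eq:leb} with $\sigma_A=\sigma_o\sigma_x$ and $\sigma_B=\sigma_o\sigma_z$. As $\sigma_A\sigma_B=\sigma_x\sigma_z$, we obtain
\[
|\rho(x)-\rho(z)|\le\frac{\varepsilon}{\la\sigma_o\sigma_x\ra\la\sigma_o\sigma_z\ra}\le\frac\varepsilon{m^4}.
\]
Since $\rho(o)=1$, summing along a geodesic gives $\rho(y)\ge1-r\varepsilon/m^4$ for every $y\in B_r$. We conclude by using $\la\sigma_o\sigma_y\ra'\ge m^2\rho(y)$.
\end{proof}

\end{document}
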